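# Brauer blocks of modular categories and finiteness of near-group fusion categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every fusion category has only finitely many extensions with two double cosets. In particular, for every finite group $G$ there are only finitely many near-group, and generalized near-group, fusion categories with group of invertible objects $G$. The main tool is a new theorem on arbitrary modular categories: simple objects whose characters are congruent modulo a prime have congruent twists.

## 1. Introduction

All categories are over $\mathbb C$. Natale [Na] studies generalized Tambara–Yamagami and near-group categories. In both, the group $G$ of invertible objects acts transitively on the remaining simple objects. Fusion categories with this property are called *generalized near-group* or *quadratic*. They include the Haagerup–Izumi categories. The near-group fusion rules are
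$$X\otimes X\cong\bigoplus_{g\in G}g\ \oplus\ \ell X .$$
A basic question is whether the multiplicity $\ell$ is bounded in terms of $G$. This is a central test case of Ostrik's question [O1] whether there are finitely many fusion categories of each rank.

**Previous results.** Near-group multiplicities were known to be bounded for the following groups:

- the trivial group and $\mathbb Z/2$ (Ostrik [O1, O2]);
- $\mathbb Z/3$ (Larson [La]);
- elementary abelian $2$-groups (Schopieray [S1]);
- $\mathbb Z/4$ (Meng–Yu [MY]);
- abelian groups of square order whose $2$-part is large compared with $|2G|$ (Schopieray–Wang–Yu [SWY]).

For general abelian $G$, [SWY] gives conductor and parity restrictions on $\ell$, but no bound. Rank-finiteness is known for weakly integral categories [ENO], modular categories [BNRW], and pivotal categories of rank at most four [O2, DPP].

**New results.** Say that a fusion subcategory $\mathcal D\subsetneq\mathcal C$ has *two double cosets* if, for any simple $V,V'\notin\mathcal D$, there are $U,U'\in\mathcal D$ with $V'\subset U\otimes V\otimes U'$. For $\mathrm{Vec}_H\subset \mathrm{Vec}_G$, this says that $G$ is doubly transitive on $G/H$.

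**Theorem A.** *Let $\mathcal D$ be any fusion category. Up to equivalence, only finitely many fusion categories contain $\mathcal D$ as a fusion subcategory with two double cosets.*

No unitary, pivotal or braided structure is assumed.

**Corollary.**

1. *For every finite group $G$, there are finitely many generalized near-group categories with group $G$. In particular, $\ell$ is bounded in terms of $G$.*
2. *For every $r$, only finitely many fusion categories of rank $r$ have a fusion subcategory of rank $r-1$.*

*Proof.* For (1), there are finitely many pointed categories with group $G$. For (2), the extra simple object spans a rank-one module category over the subcategory. The subcategory is therefore integral, and there are finitely many integral categories of each rank [ENO]. ∎

The proof gives no explicit bound, and general rank-finiteness remains open.

For a simple object $Z$ of a modular category, let $\theta_Z$ be its twist and let $\chi_Z(X)=S_{XZ}/S_{\mathbf 1Z}$ be its character. Let $\mathfrak p$ be a maximal ideal of the ring of algebraic integers. The classes of the relation $\chi_Z\equiv\chi_{Z'}\pmod{\mathfrak p}$ are the *$\mathfrak p$-blocks*.

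**Theorem B.** *In any modular category, simple objects $Z,Z'$ in the same $\mathfrak p$-block satisfy $\theta_Z\equiv\theta_{Z'}\pmod{\mathfrak p}$.*

Theorem B also extends Frobenius' theorem on the number of $\pi$-elements of a finite group to spherical fusion categories (Corollary 3.3).

Several techniques are borrowed. Congruences for traces of rotations underlie the Cauchy theorems of [KSZ, BNRW]. The unit equation is used as in [BNRW]. Second indicators were used to bound multiplicities in [O2, La]. The conductor estimate in Step 2 of Section 4 is a weak variant of one in [S2].

## 2. Background

Let $\mathcal C$ be a spherical fusion category, with dimensions $d_V$ and global dimension $f=\dim\mathcal C$. Let $\mathcal Z$ be its Drinfeld center and $F:\mathcal Z\to\mathcal C$ the forgetful functor. Let $S$ be the unitary $S$-matrix of $\mathcal Z$, let $T=\mathrm{diag}(\theta_X)$, and let $N$ be the order of $T$. Put
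$$s_X=S_{\mathbf 1X}=d_X/f.$$
The numbers $\chi_Z(X)$ and $1/s_X$ are algebraic integers. We use [EGNO] for standard facts, along with the following.

**(F1) Congruence property** [Mü1, NS2]. We have $(ST)^3=S^2=C$, the duality matrix. The resulting representation $\rho$ of $SL_2(\mathbb Z)$ factors through $SL_2(\mathbb Z/N)$ and has entries in $\mathbb Q(\zeta_N)$.

**(F2) Galois symmetry** [DLN]. Each $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ determines a permutation $\hat\sigma$ of $\mathrm{Irr}\,\mathcal Z$ such that
$$\sigma(S_{XY})=\pm S_{\hat\sigma X,Y},\qquad \theta_{\hat\sigma X}=\sigma^2(\theta_X).$$
The sign depends only on $\sigma$ and $X$. Thus $\sigma\circ\chi_X=\chi_{\hat\sigma X}$. Also $\sigma(s_X)/s_X=\pm\chi_X(\hat\sigma\mathbf 1)$ is an algebraic integer of norm one, hence a unit.

Apply $\sigma^{-1}$ to the $(\mathbf 1,X)$ entry of $STS=T^{-1}ST^{-1}$. If $\sigma(\zeta_N)=\zeta_N^m$, this gives
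$$\sum_Z s_ZS_{XZ}\theta_Z^m=\sigma^{-1}(\theta_X^{-1}s_X).\tag{1}$$

**(F3) Formal codegrees** [O2, §2]. Irreducible representations $E$ of $K(\mathcal C)\otimes\mathbb C$ correspond to the simple objects $Y_E\in\mathcal Z$ with $\mathbf 1\subset F(Y_E)$. Here $E=\mathrm{Hom}(F(Y_E),\mathbf 1)$, on which objects act by encircling. Let $f_E$ be the formal codegree and $\omega_E$ the central character of $E$. Then
$$\theta_{Y_E}=1,\qquad S_{X,Y_E}=\omega_E(F(X))/f_E .$$
The coefficient of $\mathbf 1$ in $x\in K(\mathcal C)\otimes\mathbb C$ is $\sum_E\mathrm{Tr}_E(x)/f_E$.

**(F4) Indicators** [NS1, NS2]. For simple $X\in\mathcal Z$ and $V\in\mathcal C$, the number
$$\nu^X(V)=\sum_Z[F(Z):V]\,S_{XZ}\theta_Z^2$$
is the trace of the rotation of $\mathrm{Hom}(F(X),V\otimes V)$ defined by the half-braiding of $X$. The square of this rotation is $\theta_X^{-1}$. Conventions differ by $X\mapsto X^*$, which will not matter.

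For a premodular category $\mathcal P$, put
$$G_m(\mathcal P)=\frac1{\dim\mathcal P}\sum_{X\in\mathrm{Irr}\,\mathcal P}d_X^2\theta_X^m .$$
If $\mathcal P$ is modular, Bantay's formula for the second indicator gives
$$\kappa(\mathcal P):=|G_2(\mathcal P)|^2\dim\mathcal P=\sum_X\nu_2(X)d_X.$$
Since $\nu_2(X)=\pm1$ for self-dual $X$ and $\nu_2(X)=0$ otherwise,
$$\kappa(\mathcal P)^2\equiv\dim\mathcal P\pmod 2.\tag{2}$$

## 3. Proof of Theorem B

A modular category $\mathcal P$ has center $\mathcal P\boxtimes\mathcal P^{\mathrm{rev}}$. So it suffices to treat a center $\mathcal Z$.

We will construct a module $J$ over the fusion ring $R$, on which the Frobenius map has the same trace as on $R$. This produces an element of $R$ that is a unit on a given block and is supported on a single class of twists.

### 3.1. Input from TQFT

The Reshetikhin–Turaev TQFT of $\mathcal Z$ is anomaly-free. We use three of its standard properties [Tu]. For Seifert manifolds, see also [Ha].

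The state space of the boundary of a solid torus has basis $e_X$, where $X\in\mathrm{Irr}\,\mathcal Z$ colors the core. Let $\lambda,\mu$ be the longitude and meridian. Orient them so that $S=\rho(\mathfrak s)$, where $\mathfrak s\lambda=\mu$ and $\mathfrak s\mu=-\lambda$. The Dehn twist $\mathfrak t:\lambda\mapsto\lambda+\mu$, $\mu\mapsto\mu$ acts by $\mathrm{diag}(\vartheta_X)$. Here $\vartheta=\theta$ or $\vartheta=\theta^{-1}$, according to the orientation convention.

**(T1)** A simple closed curve $v$ on the torus, colored by $X$ and given the surface framing, defines an operator $W_v(X)$. These satisfy
$$W_{gv}(X)=\rho(g)W_v(X)\rho(g)^{-1},\qquad W_\mu(X)=\mathrm{diag}_Z(\chi_Z(X)).$$

**(T2)** Consider the Seifert manifold over $S^2$ with unnormalized invariants $(a_1,b_1),\dots,(a_r,b_r)$, where $a_i>0$. Color the corresponding fibers by $X_1,\dots,X_r$. Its invariant is
$$\sum_Z s_Z^{2-r}\prod_i\rho(g_i)_{Z,X_i},\qquad\text{where } g_i\mu=-a_i\lambda+b_i\mu .$$
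Changing $g_i$ to $g_i\mathfrak t^j$ changes the framing of that fiber and multiplies the invariant by $\vartheta_{X_i}^j$.

**(T3)** A diffeomorphism of a closed surface with colored marked points acts on its state space, once framings are chosen. Its trace is the invariant of the colored mapping torus. If the diffeomorphism has order $h$, the $h$-th power of the operator is a scalar. This scalar is a product of powers of the twists of the colors, with exponents independent of the colors.

A Seifert manifold with $\sum b_i/a_i=0$ is the mapping torus of a periodic map, with the fibers as flow lines. By (T3), *the invariant in (T2) is then an algebraic integer*.

### 3.2. The module $J$

Let $p$ be the rational prime in $\mathfrak p$. Write $N=N_pN'$, where $N_p$ is a power of $p$ and $p\nmid N'$. Let $\mathcal O$ be the completion of $\mathbb Z[\zeta_N]$ at $\mathfrak p$, with residue field $\mathbb F$.

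The decomposition $SL_2(\mathbb Z/N)=SL_2(\mathbb Z/N_p)\times SL_2(\mathbb Z/N')$ gives commuting factors $S=S_pS'$. The matrix $S_p$ is symmetric. Indeed, $S^{-1}=TUT$ with $U=STS^{-1}$ symmetric, so $S_p^{-1}=T^jU^jT^j$ for a suitable $j$.

Choose an integer $m>1$, and then a power $q>1$ of $p$, such that
$$m\equiv1\ (\mathrm{mod}\ pN_p),\qquad N'\mid m,\qquad N_p\mid q,\qquad q\equiv1\ (\mathrm{mod}\ m).$$
Then $x^q=x$ on $\mathbb F$, and $T^q$ commutes with $S_p$. Reducing modulo $N_p$ and $N'$ shows that the matrices in (T2) can be taken as follows.

| $(a,b)$ | $\rho(g)$ |
|---|---|
| $(1,0)$ | $S$ |
| $(m,q)$ | $S_p$ |
| $(q,m)$ | $S'$ |
| $(m,-q)$ or $(m,-q^2)$ | $S_p^{-1}C$ |
| $(mq,-m^2-q^2)$ | $C$ |
| $(1,-q)$ | $\mathrm{diag}(\vartheta^q)\,S$ |

Regard $R=K(\mathcal Z)\otimes\mathcal O$ as a ring of functions on $\mathrm{Irr}\,\mathcal Z$, via $x(Z)=\chi_Z(x)$. Its elements are constant modulo $\mathfrak p$ on each block $B$. By lifting of idempotents, the indicator function $1_B$ lies in $R$. The algebra $1_BR/\mathfrak p1_BR$ is local with residue field $\mathbb F$.

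Let $J$ be the free $\mathcal O$-module of functions with basis
$$\varphi_X(Z)=(S_p)_{ZX}/s_Z .$$
A function $\psi$ has coordinate vector $S^{-1}(s\psi)$ in the basis $\mathrm{Irr}\,\mathcal Z$ of $R$. In the basis $(\varphi_X)$ its coordinate vector is $S_p^{-1}(s\psi)$.

**Lemma 3.1.** *Under pointwise multiplication, $RJ\subset J$, $J^q\subset J$ and $\vartheta^qJ^m\subset R$.*

*Proof.* By (T2) and the table, the $Y$-th coordinate of a product of basis elements is the invariant of a Seifert manifold whose last fiber is colored $Y^*$. In the three cases, the Seifert invariants are:

- $(1,0),(m,q),(m,-q)$;
- $q$ copies of $(m,q)$, followed by $(m,-q^2)$;
- $m$ copies of $(m,q)$, followed by $(1,-q)$.

In each case $\sum b_i/a_i=0$, so the coordinate is integral. ∎

By the multinomial theorem, $\psi\mapsto\psi^q$ therefore induces $\mathbb F$-linear maps $\mathrm{Fr}$ on both $R/\mathfrak pR$ and $J/\mathfrak pJ$. Put
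$$H=\mathrm{diag}_Z\big(S'_{Z\mathbf 1}/s_Z\big).$$

**Lemma 3.2.**

(a) *The matrix $S'^{-1}HS$ is integral and reduces to the matrix of $\mathrm{Fr}$ on $R/\mathfrak pR$.*

(b) *The matrix $HS_p$ is integral. For some integers $i,j$, the matrix $T^iHS_pT^j$ reduces to the matrix of $\mathrm{Fr}$ on $J/\mathfrak pJ$.*

*Proof.* (a) The curve $v=q\lambda+\mu$ is the closure of a framed braid whose $q$-th power is a full twist. Hence, as in [RJ],
$$W_v(X)e_{\mathbf 1}=\sum_Y\mathrm{Tr}(E_Y)\,e_Y,$$
where $E_Y$ acts on $\mathrm{Hom}(Y,X^{\otimes q})$ and $E_Y^q=\vartheta_Y$. Every eigenvalue of $E_Y$ is congruent to $\vartheta_Y\equiv\vartheta_Y^q$. Therefore
$$W_{\mathfrak t^{-q}v}(X)e_{\mathbf 1}=\rho(\mathfrak t)^{-q}W_v(X)e_{\mathbf 1}$$
is integral and congruent to the coordinate vector of $X^q$.

The class $\mathfrak t^{-q}v=q\lambda+(1-q^2)\mu$ equals $\mu$ modulo $N_p$ and $\lambda$ modulo $N'$. So the vector above is $S'^{-1}W_\mu(X)S'e_{\mathbf 1}=S'^{-1}HSe_X$.

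(b) Let $\Sigma$ be the compact Riemann surface of $y^m=x^q-1$. Color the $q$ points with $y=0$ by $X$, and the unique point at infinity by $Y^*$. Consider the commuting automorphisms
$$\gamma_1(x,y)=(x,\eta_1y),\qquad \gamma_2(x,y)=(\eta_2x,y),$$
where $\eta_1,\eta_2$ are roots of unity of orders $m$ and $q$.

In a periodic mapping torus, the invariant $b\bmod a$ of an exceptional fiber corresponds bijectively to the rotation angle of its first-return map. The last invariant is determined by the others, because $\sum b_i/a_i=0$.

The map $\gamma_1$ rotates all $q$ points with $y=0$ through the same angle. So we can choose $\eta_1$ such that its mapping torus has $q$ fibers $(m,q)$ and one fiber $(m,-q^2)$. Its invariant is the coefficient of $\varphi_Y$ in $\varphi_X^q$.

The map $\gamma_1\gamma_2$ has three exceptional orbits: $\{y=0\}$, $\{x=0\}$ and $\{\infty\}$. The first-return maps of the first two are $\gamma_1^q=\gamma_1$ and $\gamma_2^m$. So we can choose $\eta_2$ such that its mapping torus has invariants
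$$(m,q),\qquad(q,m),\qquad(mq,-m^2-q^2),$$
with colors $X,\mathbf 1,Y^*$. Its invariant is
$$\sum_Zs_Z^{-1}(S_p)_{ZX}\,S'_{Z\mathbf 1}\,\delta_{ZY}=(HS_p)_{YX}.$$

Let $\hat\gamma_1,\hat\gamma_2$ be the corresponding operators on the state space of $\Sigma$. The two invariants just computed equal $\mathrm{Tr}(\hat\gamma_1)$ and $\mathrm{Tr}(\hat\gamma_1\hat\gamma_2)$, up to framing factors. These factors are monomials in $\theta_X,\theta_Y$ with exponents independent of $X,Y$.

The commutator of $\hat\gamma_1$ and $\hat\gamma_2$ is a scalar. As $\hat\gamma_1^m$ and $\hat\gamma_2^q$ are scalars, its order divides both $m$ and $q$. So the operators commute. Since $\hat\gamma_2^q=\theta_X^a\theta_Y^b$ with $a,b$ independent of the colors, every eigenvalue of $\hat\gamma_2$ is congruent to $\theta_X^a\theta_Y^b$. Thus
$$\mathrm{Tr}(\hat\gamma_1\hat\gamma_2)\equiv\theta_X^a\theta_Y^b\,\mathrm{Tr}(\hat\gamma_1)\pmod{\mathfrak p},$$
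which proves (b). ∎

### 3.3. Comparison of traces

Fix a block $B$, and put $w_Z=H_{ZZ}(S_p)_{ZZ}$. Write $P_B$ for the diagonal projection onto $B$. Multiplication by $1_B$ on $R$ has matrix $S^{-1}P_BS$.

On the local algebra $1_BR/\mathfrak p1_BR$, the map $\mathrm{Fr}$ fixes the identity and is nilpotent on the radical. Its trace is therefore $1$. Lemma 3.2(a) gives
$$\sum_{Z\in B}w_Z=\mathrm{Tr}(S'^{-1}HP_BS)\equiv1\pmod{\mathfrak p}.\tag{3}$$

For an $N'$-th root of unity $\zeta$, let $P_\zeta$ be the diagonal projection onto the objects with $\theta\equiv\zeta$. Let $B_\zeta$ be the set of such objects in $B$. The matrix $P_\zeta$ is a spectral projection of $T^q$, so it commutes with $S_p$. Hence multiplication by $1_{B_\zeta}$ has matrix $(S_p^{-1}P_BS_p)P_\zeta$ in the basis $(\varphi_X)$. This matrix is integral, by Lemma 3.1.

So $J_\zeta=1_{B_\zeta}J$ is a direct summand of $J$, and it is closed under $q$-th powers. By Lemma 3.2(b), the sum $\sum_{Z\in B_\zeta}w_Z$ is integral and
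$$\mathrm{Tr}\big(\mathrm{Fr}\mid J_\zeta/\mathfrak pJ_\zeta\big)\equiv\zeta^{i+j}\sum_{Z\in B_\zeta}w_Z .$$

By (3), this trace is nonzero for some $\zeta$. For that $\zeta$, the map $\mathrm{Fr}$ is not nilpotent. So there is $\varphi\in J_\zeta$ whose powers $\varphi^{q^h}$ do not tend to zero $\mathfrak p$-adically.

By Lemma 3.1, $\psi=\vartheta^q\varphi^m$ lies in $R$. It vanishes outside $B_\zeta$, and at least one of its values is a unit. Since $\psi$ is constant modulo $\mathfrak p$ on $B$, it vanishes nowhere on $B$. Therefore $B=B_\zeta$. This proves Theorem B. ∎

**Corollary 3.3.** *Let $\mathcal C$ be spherical, and suppose that the $p$-part of $N$ divides $h$. Then $\sum_Vd_V\nu_h(V)$ is divisible by $\dim\mathcal C$ at every prime above $p$.*

*Proof.* By [NS1], the quotient equals $\sum_Zs_Z^2\theta_Z^h$. This is the coefficient of $\mathbf 1$ in the function $\theta^h$. That function is constant on $\mathfrak p$-blocks, so it lies in $R$. ∎

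For $\mathcal C=\mathrm{Vec}_G$, the sum counts the solutions of $g^h=1$.

## 4. Proof of Theorem A

We need one consequence of the unit equation.

**Lemma 4.1.** *Fix a number field $L$ and a finite set $\Omega$ of primes. Consider pairs of $\Omega$-units $x,y\ne-1$ in $L$ such that $(1+x)/(1+y)$ is an $\Omega$-unit. All but finitely many such pairs satisfy $y=x^{\pm1}$.*

*Proof.* With $\eta=(1+x)/(1+y)$ we have $\eta+\eta y-x=1$. By [Ev], there are finitely many solutions without a vanishing subsum. A vanishing subsum gives $\eta=x$ and $y=x^{-1}$, or $\eta=1$ and $y=x$. ∎

Suppose Theorem A fails. By Ocneanu rigidity, there is a sequence of categories $\mathcal C\supset\mathcal D$ with two double cosets and $\mathrm{FPdim}\,\mathcal C\to\infty$.

Sphericalization [ENO] preserves the hypothesis, because the two lifts of a simple object differ by an invertible object lying over $\mathbf 1$. So we may assume that each $\mathcal C$ is spherical and induces a fixed spherical structure on $\mathcal D$.

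We suppress the index of the sequence and pass to subsequences freely. *Constant* means independent of the index. Any quantity ranging over a finite set may be assumed constant.

### Step 1. The object $b$

Write $\mathcal C=\mathcal D\oplus\mathcal M$. Then $\mathcal M$ is an indecomposable $\mathcal D$-bimodule category. There are finitely many possibilities for the based bimodule $K(\mathcal M)$ [EGNO, §3.4], so we assume it constant, together with its duality involution. Define $n,n_+,t,u$ by
$$n=\dim\mathcal D,\qquad f=\dim\mathcal C=n(1+t),$$
$$n_+=\mathrm{FPdim}\,\mathcal D,\qquad f_+=\mathrm{FPdim}\,\mathcal C=n_+(1+u).$$
Then $t$ is totally positive and $u\to\infty$.

Let $e=n^{-1}\sum_{U\in\mathrm{Irr}\,\mathcal D}d_UU$, an idempotent. The spherical trace of $\mathcal C$ is a bimodule trace on $\mathcal M$. So the dimension matrix of $\mathcal M$ has rank one [Scha, Proposition 5.7]. Equivalently, $x\mapsto exe$ has rank one on $K(\mathcal M)\otimes\mathbb C$. Together with the Perron–Frobenius theorem, this gives real algebraic constants $c_V$ and $c_V^+>0$ with
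$$d_V=c_V\sqrt t,\qquad \mathrm{FPdim}\,V=c_V^+\sqrt u\qquad(V\in\mathrm{Irr}\,\mathcal M).\tag{4}$$

Let $\mathcal A=\{X\in\mathcal Z:F(X)\in\mathcal D\}$. By (4), *objects of $\mathcal Z$ of bounded Frobenius–Perron dimension eventually lie in $\mathcal A$*.

Let $A\in\mathcal Z$ be the étale algebra attached to $\mathcal D$ in [DMNO, Theorem 4.10]. It has $\mathrm{FPdim}\,A=1+u$. The space $\mathrm{Hom}(X,A)$ consists of the maps $F(X)\to\mathbf 1$ compatible with the half-braidings against objects of $\mathcal D$. These maps form the image of encircling by $e$ [KB, §2]. Hence $[A:Y_E]=\mathrm{Tr}_E(e)$.

Since $e(K(\mathcal C)\otimes\mathbb C)e$ has dimension two, we obtain
$$A=\mathbf 1\oplus b,\qquad b\text{ simple},\qquad\mathrm{FPdim}\,b=u .$$

For simple $X\in\mathcal Z$, let $\alpha_X$ be the dimension of the $\mathcal D$-part of $F(X)$, and let $\tau_X=\chi_X(b)$. Computing the coefficient of $\mathbf 1$ in $F(X)e$ by (F3) gives
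$$s_X+S_{bX}=s_X(1+\tau_X)=\alpha_X/n.\tag{5}$$
Thus $\tau_X=t$ if and only if $\alpha_X=d_X$. In particular $\tau_X=t$ for $X\in\mathcal A$, and $d_b=t$.

For $U\in\mathrm{Irr}\,\mathcal D$, the sum
$$\sum_X[F(X):U]^2=\sum_{V\in\mathrm{Irr}\,\mathcal C}\dim\mathrm{Hom}(V\otimes U,U\otimes V)$$
is constant. So *boundedly many $X$ have $\alpha_X\neq0$, and the values $\alpha_X$ lie in a finite set*.

### Step 2. The number $u$ is a unit in a fixed quadratic field

Square $\sum_{V\in\mathrm{Irr}\,\mathcal M}c_V^+V$ and take Frobenius–Perron dimensions. The $\mathcal D$-part contributes $n_+^2$, so
$$n_+^2u=n_+^2+\sqrt u\sum_{V,V',W\in\mathrm{Irr}\,\mathcal M}N_{VV'}^W\,c_V^+c_{V'}^+c_W^+ .$$
Hence $u+u^{-1}$ has bounded denominator and lies in a fixed number field $L_0$. Since $u$ and $n_+$ are cyclotomic, we may take $L_0$ abelian and containing $n_+$.

We claim that $u$ itself lies in a fixed number field. Suppose $u\notin L_0$. The nontrivial automorphism $\iota$ of $L_0(u)/L_0$ inverts $u$, so
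$$\iota(1/f_+)-1/f_+\longrightarrow1/n_+ .$$
Expand $\sigma\mapsto\sigma(1/f_+)$ in characters of $\mathrm{Gal}(L_0(u)/\mathbb Q)$, an abelian group of constant order. Some character $\psi$ with $\psi(\iota)=-1$ has its coefficient bounded away from zero.

Let $Y_+\in\mathcal Z$ correspond to the character $\mathrm{FPdim}$ under (F3), so that
$$S_{X,Y_+}=\mathrm{FPdim}(X)/f_+ .\tag{6}$$
Average (1), with $X=Y_+$, against $\psi$. We have $\sum_Z|s_ZS_{Y_+Z}|\le1$. So the standard bound for Gauss sums shows that the coefficient is at most $\sqrt\Delta/\phi(\Delta)$ in absolute value. Here $\Delta$ is the conductor of $\psi$ and $\phi$ is Euler's function. Thus $\Delta$ is bounded. Since $u\in L_0(\zeta_\Delta)$, the claim follows.

By (F2), each $\sigma(f_+)/f_+$ is a unit. Lemma 4.1 now gives $\sigma(u)=u^{\pm1}$ for all $\sigma$. The algebraic integer $u=\mathrm{FPdim}\,b$ is not rational, because $u\to\infty$ while $u+u^{-1}$ has bounded denominator. Hence
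$$u=\varepsilon^k,\qquad k\to\infty,$$
where $\varepsilon>1$ generates the totally positive units of a constant real quadratic field $K$.

By the primitive divisor theorem [Schi], there is a prime $\mathfrak p$ modulo which $\varepsilon$ has order exactly $2k$. Fix such a prime of the ring of all algebraic integers. Then $u\equiv-1\pmod{\mathfrak p}$. The residue characteristic tends to infinity, so *every nonzero constant is eventually a $\mathfrak p$-unit*.

### Step 3. We may assume $t=u$

Put $a_\sigma=\hat\sigma\mathbf 1$ if $\sigma(u)=u$, and $a_\sigma=\hat\sigma b$ if $\sigma(u)=u^{-1}$. In both cases, (F2) and (6) give $\mathrm{FPdim}\,a_\sigma=n_+/\sigma(n_+)$. So $a_\sigma\in\mathcal A$, and $d_{a_\sigma}$ lies in a finite set.

If $\sigma(u)=u$, then $\sigma(t)=\sigma(\tau_{\mathbf 1})=\tau_{a_\sigma}=t$. Hence $t\in K$. Denote conjugation in $K$ by a prime.

If $\sigma(u)=u^{-1}$, then
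$$|d_{a_\sigma}|=f\,\sigma(t/f)=\frac n{\sigma(n)}\,c,\qquad\text{where } c=\frac{1+t}{1+1/t'} .$$
So $c$ is constant. Since $cc'=tt'$, we have $1+t=c+t/c'$.

Now $f/f_+=d_{Y_+}$ is an algebraic integer, so $t\equiv-1\pmod{\mathfrak p}$. In particular $t$ is not constant. The last equation then forces $c=1$, so $tt'=1$ and $t=\varepsilon^j$ for some $j$. Both $t$ and $t'$ are eigenvalues of multiplication by $b$, so $|j|\le k$. The congruence gives $j=\pm k$.

Applying one Galois automorphism to the whole sequence if necessary, we assume from now on that
$$t=u=\varepsilon^k.$$
By (4) and (5), all the numbers $s_X$ and $\tau_X$ lie in a fixed Galois number field.

### Step 4. The subcategory $\mathcal A$

Let $\mathcal B\subset\mathcal Z$ be the fusion subcategory generated by $b$. By Perron–Frobenius, the only character of $K(\mathcal B)$ with value $\mathrm{FPdim}\,b=t$ at $b$ is $\mathrm{FPdim}$. Hence dimensions in $\mathcal B$ are positive. Also, $\tau_X=t$ if and only if $\chi_X=\dim$ on $\mathcal B$, which means that $X$ lies in the centralizer $\mathcal B'$ [Mü2]. In particular $\mathcal A\subset\mathcal B'$.

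Simple objects of $\mathcal B'$ have $d_X=\alpha_X$. So $\dim\mathcal B'$ lies in a finite set, by Step 1. There are finitely many fusion categories of each global dimension [O3]. The simple objects of $\mathcal B'$ therefore have bounded Frobenius–Perron dimension, and lie in $\mathcal A$. We conclude that
$$\mathcal A=\mathcal B',\qquad\mathcal B=\mathcal A',\qquad\mathrm{Irr}\,\mathcal A=\{X:\tau_X=t\}.$$

Restricting half-braidings gives a ribbon functor $\mathcal A\to\mathcal Z(\mathcal D)$. It is fully faithful, since $\mathrm{Hom}_{\mathcal Z(\mathcal D)}(X,\mathbf 1)=\mathrm{Hom}_{\mathcal Z}(X,\mathbf 1\oplus b)$ and $b\notin\mathcal A$. So we regard $\mathcal A$ as a constant subcategory of $\mathcal Z(\mathcal D)$.

In particular, all the numbers $\chi_X(a_\sigma)$ lie in a finite set. By (F2),
$$\pm\chi_X(a_\sigma)\,s_X=\begin{cases}\sigma(s_X)&\text{if }\sigma(t)=t,\\ \sigma(\tau_Xs_X)&\text{if }\sigma(t)=t^{-1}.\end{cases}\tag{7}$$

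### Step 5. Three types of objects

*Choose a simple object $X$ in each center of the sequence. Along a subsequence, one of the following holds:*

- (a) $\alpha_X\ne0$ *is constant, and* $\tau_X=\pm\varepsilon^j$ *with* $j\to+\infty$ *or* $j\to-\infty$;
- (b) $s_X$ *is constant;*
- (c) $\alpha_X=0$, *and every conjugate of* $s_X$ *tends to zero.*

Suppose first that $\alpha_X=0$. Then $\tau_X=-1$, so by (7) the ratios $\sigma(s_X)/s_X$ lie in a finite set. Either (c) holds along a subsequence, or all conjugates of the algebraic integer $1/s_X$ are bounded. The latter gives (b).

Suppose now that $\alpha_X$ is a nonzero constant. If $\tau_X$ is constant along a subsequence, (5) gives (b). So assume that $\tau_X$ leaves every finite set.

By (7) and (F2), $\tau_X$ is a unit times an element of a finite set. In particular it is irrational. By (5) and (F2), each $(1+\sigma\tau_X)/(1+\tau_X)$ is a constant times a unit. Lemma 4.1 shows that $\tau_X$ is a quadratic unit of norm one.

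If $\tau_X\notin K$, choose $\sigma$ fixing $K$ and inverting $\tau_X$. By (5), $\sigma(s_X)/s_X$ is then a nonzero constant times $\tau_X$, which contradicts (7). So $\tau_X\in K$, and (a) holds. This proves the claim.

Label the boundedly many objects with $\alpha_X\ne0$ consistently along the sequence, so that each has type (a) or (b). Let $\mathcal I_+$ and $\mathcal I_-$ consist of those of type (a) with $j\to+\infty$ and $j\to-\infty$, respectively. Put
$$\xi=\sum_{X\in\mathcal I_+}\alpha_XX-\sum_{X\in\mathcal I_-}\alpha_XX .$$
In the next two steps, fix $\sigma$ with $\sigma(t)=t^{-1}$. Call a simple object $Z$ *even* if $\theta_Z$ has even order.

### Step 6. We have $\chi_Z(\xi)=0$ for every even $Z$

Let $P$ be the diagonal projection onto the even objects, and let $\Pi=S^{-1}PS$. This is the matrix of multiplication by the indicator function of the even objects. We must show that $\Pi\xi=0$.

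The set of even objects is Galois stable, so $\Pi$ is rational. **By Theorem B, this set is a union of blocks at every odd prime.** Hence $\Pi$ has entries in $\mathbb Z[1/2]$.

Moreover, $f^2\Pi$ has algebraic integer entries. At a prime of $K$ above $2$, the closure of $\varepsilon^{\mathbb Z}$ is the product of $\mathbb Z_2$ and a finite group of odd order. It therefore does not contain $-1$. So the $2$-adic valuation of $f=n(1+\varepsilon^k)$ is bounded, and $\Pi$ has bounded denominators.

Each row of the orthogonal projection $\Pi$ has length at most one. So each row has boundedly many nonzero entries, taken from a finite set.

Suppose that $\Pi\xi\ne0$ along a subsequence. Choose a row $(\pi_X)$ with $\sum\pi_X\xi_X\ne0$. We may assume that its nonzero entries are constant, and that each object in its support has a fixed type and, if labeled, a fixed label.

Since $\mathbf 1$ is not even, $\Pi s=S^{-1}Pe_{\mathbf 1}=0$. Thus $\sum\pi_Xs_X=0$. Let $\beta$ be the constant contribution of the objects of type (b) to this sum. Take the limit of this identity and of its $\sigma$-conjugate, using (5). This gives
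$$\beta+\sum_{\mathcal I_-}\pi_X\alpha_X/n=0,\qquad \sigma\Big(\beta+\sum_{\mathcal I_+}\pi_X\alpha_X/n\Big)=0 .$$
Hence $\sum\pi_X\xi_X=0$, a contradiction.

### Step 7. If $Z\in\mathcal B$ is even, then $s_Z$ is $\mathfrak p$-integral

By Step 6,
$$\sum_{X\in\mathcal I_+}\frac{\alpha_X}nS_{XZ}-\sum_{X\in\mathcal I_-}\frac{\alpha_X}nS_{XZ}=0.\tag{8}$$

Consider a term with $\tau_X\ne t^{\pm1}$. Then $\tau_X=\pm\varepsilon^j$ with $0<|j|\le k$. Since $\varepsilon$ has order $2k$ modulo $\mathfrak p$, the number $1+\tau_X$ is a $\mathfrak p$-unit. So $s_X$ and $S_{XZ}=s_X\chi_X(Z)$ are $\mathfrak p$-integral.

The terms with $\tau_X=t$ are indexed by $\mathrm{Irr}\,\mathcal A$. Since $Z$ centralizes $\mathcal A$, their sum is $(\dim\mathcal A/n)s_Z$. The terms with $\tau_X=t^{-1}$ are indexed by $\hat\sigma(\mathrm{Irr}\,\mathcal A)$. By (F2) and (5), their sum is $\sigma\big((\dim\mathcal A/n)s_Z\big)$.

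Since $\hat\sigma b\in\mathcal A$, the ratio $\sigma(S_{bZ})/s_Z$ is the same for all simple $Z\in\mathcal B$. At $Z=\mathbf 1$ it equals $n/\sigma(n)$. So (5) gives
$$\sigma(s_Z)=\sigma(\alpha_Z/n)-\frac n{\sigma(n)}\,s_Z .$$
Substituting in (8), we find that
$$n\left(\frac{\dim\mathcal A}{n^2}+\sigma\Big(\frac{\dim\mathcal A}{n^2}\Big)\right)s_Z$$
is $\mathfrak p$-integral. The coefficient is a positive constant, hence a $\mathfrak p$-unit. This proves the claim.

### Step 8. The second Gauss sum of $\mathcal B$

Let $\mathcal B_0$ be the centralizer of $\mathcal A$ in $\mathcal Z(\mathcal D)$. By [Mü2], $\dim\mathcal B=f^2/\dim\mathcal A$ and $\dim\mathcal B_0=n^2/\dim\mathcal A$. Also, for every $m$,
$$G_m(\mathcal B)=\dim\mathcal A\sum_{Z\in\mathrm{Irr}\,\mathcal B}s_Z^2\theta_Z^m=\sum_{a\in\mathrm{Irr}\,\mathcal A}d_a\sum_{Z\in\mathrm{Irr}\,\mathcal Z}s_ZS_{aZ}\theta_Z^m.\tag{9}$$

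For $m=2$, (F4) turns this into
$$fG_2(\mathcal B)=\sum_{V\in\mathrm{Irr}\,\mathcal C}d_V\sum_ad_a\nu^a(V).$$
For $V\in\mathcal D$, the rotation is computed inside $\mathcal D$. By the same formula for $\mathcal D$, these terms sum to the constant $x=nG_2(\mathcal B_0)$. For $V\in\mathcal M$, the space $\mathrm{Hom}(F(a),V\otimes V)$ has constant dimension, so $\nu^a(V)$ lies in a finite set. By (4),
$$fG_2(\mathcal B)=x+y\sqrt t,\qquad y\text{ constant}.$$

Next choose $m$ prime to $N$ and congruent to $2$ modulo the odd part of $N$. Let $\gamma$ be a Galois automorphism with $\gamma(\zeta_N)=\zeta_N^m$. By (1) and (9),
$$fG_m(\mathcal B)=\frac f{\gamma^{-1}(f)}\sum_ad_a\,\gamma^{-1}(\theta_a^{-1}d_a)=h\,t^i,$$
where $h$ and $i\in\{0,1\}$ may be assumed constant.

Only even objects contribute to $G_2(\mathcal B)-G_m(\mathcal B)$. By Step 7, this difference and its complex conjugate are $\mathfrak p$-integral. Since $f\equiv0$ and $t\equiv-1$, the constant $z=(-1)^ih-x$ satisfies
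$$y\sqrt t\equiv z,\qquad\bar y\sqrt t\equiv\bar z\pmod{\mathfrak p}.$$
Multiplying gives $|y|^2+|z|^2\equiv0\pmod{\mathfrak p}$. This number is constant, so it is zero. Hence $y=z=0$, and
$$fG_2(\mathcal B)=nG_2(\mathcal B_0),\qquad|G_2(\mathcal B)|=t^{-i}|G_m(\mathcal B)|.\tag{10}$$

### Step 9. A contradiction modulo 2

The Müger center $\mathcal E$ of $\mathcal A$ is also the Müger center of $\mathcal B$ and of $\mathcal B_0$. Its simple objects $X$ have positive dimension and twist $\pm1$. Since $s_X=d_X/f$ is not $\mathfrak p$-integral, Step 7 shows that the twist is $1$.

Therefore $\mathcal B$ and $\mathcal B_0$ have modularizations $\mathcal Y$ and $\mathcal Y_0$ [Br]. Modularization divides the global dimension by $\dim\mathcal E$. It preserves twists and maps the regular element to a multiple of the regular element, so it preserves every $G_m$. Thus
$$\dim\mathcal Y=(1+t)^2\dim\mathcal Y_0,$$
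and the first identity in (10) gives $\kappa(\mathcal Y)=\kappa(\mathcal Y_0)$.

By (2), we have $(1+t)^2\dim\mathcal Y_0\equiv\dim\mathcal Y_0\pmod2$. Since $t$ is a unit, this gives $\dim\mathcal Y_0\equiv0\pmod2$. Hence
$$\kappa(\mathcal Y)^2\equiv0\pmod2.$$

On the other hand, apply (1) to $\mathcal Z(\mathcal Y)=\mathcal Y\boxtimes\mathcal Y^{\mathrm{rev}}$ with $X=\mathbf 1$. It gives $|G_m(\mathcal Y)|^2=1/\gamma^{-1}(\dim\mathcal Y)$. By the second identity in (10),
$$\kappa(\mathcal Y)=t^{-2i}\,\frac{\dim\mathcal Y}{\gamma^{-1}(\dim\mathcal Y)} .$$
This is a unit by (F2), so its square is not divisible by $2$. The contradiction proves Theorem A. ∎
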